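\documentclass[11pt]{amsart}

\usepackage{amssymb}

\swapnumbers
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{eg}[equation]{Example}
\numberwithin{equation}{section}

\newenvironment{borel}[1]%
{\smallskip\refstepcounter{equation}\noindent\textbf{\theequation. #1.}}%
{\par\smallskip}

\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cls}[1]{X\langle #1\rangle}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{$R$-equivalence on intersections of two quadrics}
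\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Two rational points joined by a chain of rational curves are rationally equivalent as zero-cycles. We prove the converse for smooth complete intersections of two quadrics, in every dimension, over an infinite perfect field of characteristic not $2$. We also show that each zero-cycle of degree $1$ on such a variety is equivalent to a rational point. It follows that over a number field these varieties have only finitely many $R$-equivalence classes.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

There are two classical ways to compare the rational points of a smooth projective variety $X$ over a field $k$. They are related by a map
\[
X(k)/R \longrightarrow \CH_0(X).
\]
On the left are Manin's $R$-equivalence classes \cite{Ma}: two points are identified if a chain of $k$-morphisms $\PP^1 \to X$ joins them. On the right is the Chow group of zero-cycles. The Chow group has norm maps and can often be computed by $K$-theory. Much less is known about $X(k)/R$. For example, Colliot-Th\'el\`ene has asked whether it is finite when $X$ is rationally connected and $k$ is a number field \cite[Question 10.12]{CT11}.

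A smooth quadric of positive dimension has at most one $R$-equivalence class. We consider the next case, a smooth complete intersection $X \subset \PP^N$ of two quadrics with $N \ge 4$, and answer the question:
\begin{equation} \label{ques}
\text{\emph{When are two rational points of $X$ $R$-equivalent?}}
\end{equation}
We fix an infinite perfect field $k$ of characteristic $\ne 2$. Let $X$ be defined by quadratic forms $q$ and $q'$ on a $k$-vector space $V$ of dimension $N+1$. Write $\varphi$ for the form $q' + sq$ over $k(s)$ and $\beta$ for its polar bilinear form. We represent points of $X$ by vectors in $V$.

\begin{thm} \label{MT}
For $x, y \in X(k)$, the following are equivalent:
\begin{enumerate}
\item $x$ and $y$ are $R$-equivalent.
\item $x$ and $y$ have the same class in $\CH_0(X)$.
\item $\beta(x,y)$ is zero, or it is the product of an element of $k^\times$ and an odd number of values $\varphi(u)$, where $u \in V \otimes k(s)$ and $\beta(x,u) = 0$.
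\end{enumerate}
Furthermore, every zero-cycle of degree $1$ on $X$ is rationally equivalent to a $k$-point.
\end{thm}

In other words, $X(k)/R$ is in bijection with the set of classes of degree $1$ in $\CH_0(X)$. Known results on Chow groups can therefore be read as results on rational curves.

\begin{cor} \label{number}
Let $k$ be a number field. Then $X(k)/R$ is finite. If $N \ge 6$, two $k$-points of $X$ are $R$-equivalent if and only if they lie in the same connected component of $X(k_v)$ for every real place $v$.
\end{cor}

Question \eqref{ques} was studied by Colliot-Th\'el\`ene, Sansuc, and Swinnerton-Dyer \cite{CSS}, who treated several special families, including Ch\^atelet surfaces. Conic bundles with four degenerate fibers were handled in \cite{CSk87}. The case $N = 4$ was settled only recently, by Tschinkel and Zhang \cite{TZ}. They proved that a universal torsor over a quartic del Pezzo surface is rational once it has a rational point, and this gives both the implication (2)$\Rightarrow$(1) and finiteness for surfaces. For $N \ge 5$ the N\'eron-Severi torus is split, so universal torsors do not distinguish between rational points. To our knowledge the implication and the finiteness were open there; see \cite{Zh} for a finiteness result on complete intersections of large dimension. Our proof treats all $N \ge 4$ at once and does not use \cite{TZ}.

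Some parts of the theorem are older. The equivalence of (2) and (3) is a translation of a theorem of Colliot-Th\'el\`ene and Skorobogatov \cite{CSk93}. That a zero-cycle of degree $1$ forces $X(k)$ to be nonempty follows from the theorems of Springer \cite{Sp}, Amer \cite{Am}, and Brumer \cite{Br}. For $N = 4$, the last sentence of the theorem goes back to \cite{CC}.

Our argument resembles a step in the proof of the isotropy criterion of Garibaldi and Petersson for groups of outer type $E_6$ \cite{GP}. They start with a solution of a system of quadratic equations over a quadratic extension, put it together with its conjugate, and obtain a rational solution from what is left over. In their setting, orthogonal conjugate primitive idempotents $e$ and $\iota(e)$ leave the rational idempotent $1 - e - \iota(e)$. We do this with $n$ conjugate points of $X$, for $n$ odd. They lie on a distinguished rational curve in the quadric $q = 0$, and what is left over is a set of $n-2$ further points of $X$. As in Springer's theorem, iterating leads to a rational point. The main work is to show that the $R$-equivalence class of this point is well defined, including in degenerate cases, and to compute it. For that we use a theorem of Kahn and Sujatha \cite{KS}. No result on Albert algebras is needed.

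It is clear that (1) implies (2). We prove that (2) implies (1) in \ref{imp21} and that (2) is equivalent to (3) in \ref{imp23}. The last claim of the theorem is proved in \ref{furthermore}, and Corollary \ref{number} in \ref{pf.number}.

\section{Notation and reminders}

Because $X$ is smooth, the discriminant of the pencil spanned by $q$ and $q'$ has $N+1$ distinct roots \cite[Prop.~2.1]{Re}. Until \S\ref{form} we choose the basis of the pencil so that $q$ is nondegenerate. We write $Q$ for the quadric $q = 0$ and put $b(u,v) := q(u+v) - q(u) - q(v)$.

A \emph{variety} is an integral separated $k$-scheme of finite type. The $R$-equivalence class of a point $x$ is denoted by $[x]$.

Let $h \in \CH_0(X)$ be the class of the intersection of $X$ with a plane; it has degree $4$. If $z$ is a zero-cycle of odd degree on $X$, or on $X_F$ for an extension $F/k$, then exactly one expression $\pm z + mh$ with $m \in \Z$ has degree $1$. We write $\nu(z)$ for its class. By this uniqueness,
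\begin{equation} \label{nu}
\text{$\nu(z) = \nu(z')$ whenever the class of $z + z'$ is a multiple of $h$.}
\end{equation}

\begin{borel}{$R$-equivalence classes in families} \label{KS}
For a smooth variety $U$, put
\[
\cls{U} := X(k(U))/R.
\]
By \cite[Th.~1(a)]{KS}, this is the set of morphisms from $U$ to $X$ in the category obtained from smooth varieties by inverting the birational morphisms. (See also \cite[\S6]{AM}.) We use the following consequences.
\begin{itemize}
\item Every morphism $\gamma \colon U' \to U$ of smooth varieties, dominant or not, induces a map $\gamma^* \colon \cls{U} \to \cls{U'}$, and this is functorial in $\gamma$.
\item If $\gamma$ is an open immersion, then $\gamma^*$ is the identity.
\item If $f \colon U \to X$ is a morphism, then $\gamma^*[f] = [f \gamma]$.
\end{itemize}
In particular, an element $\Phi \in \cls{U}$ has a value $\Phi(u) := u^* \Phi \in X(k)/R$ at \emph{every} point $u \in U(k)$.
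\end{borel}

\begin{lem} \label{line}
Let $B$ be a nonempty open subset of $\PP^1$, let $\gamma \colon B \to U$ be a morphism to a smooth variety, and let $\Phi \in \cls{U}$. Then $\Phi(\gamma(a))$ is the same for all $a \in B(k)$.
\end{lem}

\begin{proof}
The class $\gamma^*\Phi$ is represented by a rational map $B \dashrightarrow X$, which extends to a morphism $f \colon \PP^1 \to X$. Hence $\Phi(\gamma(a)) = [f(a)]$.
\end{proof}

\begin{borel}{The varieties $W_n$}
Let $Y$ be a smooth, projective, geometrically connected variety. For a $k$-scheme $S$, consider the pairs $(D, g)$ where $D \subset \PP^1_S$ is a relative effective Cartier divisor of degree $n$ and $g \colon D \to Y$ is a morphism.

This functor is represented by a scheme $W_n(Y)$, namely the Weil restriction of $Y$ along the universal divisor over $\PP^n$. It is smooth over $\PP^n$ \cite[\S7.6]{BLR}. Its geometric fibers are products of jet schemes of $Y$, hence are connected. So $W_n(Y)$ is a smooth, geometrically irreducible variety.

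We abbreviate $W_n(X)$ to $W_n$. Note that $W_1 = \PP^1 \times X$. A point $(D,g)$ of $W_n$ with values in a field has an associated effective zero-cycle $g_*[D]$ of degree $n$.
\end{borel}

A \emph{curve section} of $X$ is a smooth curve of the form $E = X \cap \Lambda$, where $\Lambda$ is a $3$-dimensional linear subspace of $\PP^N$ defined over $k$. Such a curve has genus $1$ and spans $\Lambda$.

\begin{lem} \label{bertini}
Curve sections exist, and every $x \in X(k)$ lies on one.
\end{lem}

\begin{proof}
Existence is Bertini's theorem. For the second claim it suffices, by induction on $N$, to show that a general hyperplane through $x$ is nowhere tangent to $X$.

The hyperplanes tangent to $X$ at a geometric point $y$ form a pencil. Exactly one of them passes through $x$, unless $x$ lies in the tangent space at $y$. In that case $y$ lies in the tangent space at $x$, since both conditions say that $\beta(x,y) = 0$. Such points $y$ form a subset of $X$ of dimension at most $N-3$.

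The tangent hyperplanes through $x$ therefore form a family of dimension at most $N-2$. All hyperplanes through $x$ form a space $\PP^{N-1}$, and $k$ is infinite.
\end{proof}

\section{Curves through an odd number of points}

In this section $n \ge 3$ is odd. We construct a rational map from $W_n$ to $W_{n-2}$.

\begin{borel}{Interpolation} \label{interp}
Let $\Omega$ be an algebraically closed extension of $k$. Take a point $(D,g) \in W_n(\Omega)$ such that $D$ consists of distinct points $a_1, \dots, a_n$ of $\A^1$. Choose vectors $x_i \in V \otimes \Omega$ representing $g(a_i)$, and put $P(t) := \prod (t - a_i)$.

By Lagrange interpolation, the polynomials $f \in V \otimes \Omega[t]$ of degree at most $n-1$ with $f(a_i) \in \Omega x_i$ for all $i$ are the polynomials
\[
f_c := P(t) \sum_{i=1}^n \frac{c_i x_i}{t - a_i} \qquad (c \in \Omega^n).
\]
We view $f_c$ as a binary form of degree $n-1$ with coefficients in $V \otimes \Omega$. Since $q(x_i) = 0$, partial fractions give
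\begin{equation} \label{qf}
q(f_c) = P^2 \sum_{i<j} \frac{c_i c_j\, b(x_i,x_j)}{(t-a_i)(t-a_j)} = P^2 \sum_{i=1}^n \frac{c_i\, (Ac)_i}{t - a_i},
\end{equation}
where $A$ is the matrix with entries
\[
A_{ij} := \frac{b(x_i,x_j)}{a_i - a_j} \quad (i \ne j), \qquad A_{ii} := 0.
\]
This matrix is alternating of odd size. Its kernel therefore contains the vector whose $i$th coordinate is $(-1)^i \operatorname{Pf} A^{(i)}$, where $A^{(i)}$ is obtained by deleting the $i$th row and column.
\end{borel}

\begin{lem} \label{bpf}
Suppose that all the Pfaffians $\operatorname{Pf} A^{(i)}$ are nonzero. Then the kernel of $A$ is spanned by a vector $c$ with nonzero coordinates, and $f_c$ has no zero on $\PP^1$. Thus $f_c$ defines a morphism $f \colon \PP^1 \to Q$ of degree $n-1$ extending $g$.
\end{lem}

\begin{proof}
The matrix $A$ has rank $n-1$, which gives the first claim. We have $q(f_c) = 0$ by \eqref{qf}, and $f_c(a_i)$ is a nonzero multiple of $x_i$.

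Suppose that $f_c = \lambda \tilde f$ for a linear binary form $\lambda$. Let $\mu$ be any linear binary form with no zero on $D$. Then $\mu \tilde f$ equals $f_{c'}$ for some $c'$ with nonzero coordinates, and $q(f_{c'}) = 0$. By \eqref{qf}, $c'$ lies in the kernel of $A$. So every such $\mu$ is proportional to $\lambda$, which is absurd.
\end{proof}

The existence of a single such curve agrees with the quantum cohomology count for quadrics in \cite{BP}.

\begin{defn} \label{good}
We call $(D,g)$ \emph{good} if $D$ is a reduced subscheme of $\A^1$, the hypothesis of Lemma \ref{bpf} holds, and $q'(f_c) \ne 0$. In that case the divisor of $q'(f_c)$ on $\PP^1$ has degree $2n-2$ and contains $D$. Write it as $D + D'$. The morphism $f$ maps $D'$ into $X$, and we put
\[
\rho(D,g) := (D', f|_{D'}) \in W_{n-2}(\Omega).
\]
\end{defn}

On the open subset of $W_n$ where $D$ is \'etale and avoids $\infty$, the $a_i$ and $x_i$ can be chosen as regular functions locally in the \'etale topology. Then $A$, $c$, and $f_c$ are regular too. Reordering the points or rescaling the $x_i$ multiplies $f_c$ by a unit. Hence the good points form an open subscheme $W_n^\circ$ of $W_n$, and by descent
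\[
\rho \colon W_n^\circ \to W_{n-2}
\]
is a morphism over $k$. Likewise, the curve $f$ attached to a point of $W_n^\circ(F)$ is defined over $F$, for every field $F \supseteq k$.

\begin{lem} \label{nonempty}
Let $E = X \cap \Lambda$ be a curve section. Then $W_n(E)$ meets $W_n^\circ$, and $\rho$ maps $W_n(E) \cap W_n^\circ$ into $W_{n-2}(E)$. In particular, $W_n^\circ$ is dense in $W_n$.
\end{lem}

\begin{proof}
The form $q$ is not zero on $\Lambda$, and $E$ spans $\Lambda$. So $b$ does not vanish identically on $E \times E$.

Multiply $\operatorname{Pf} A^{(n)}$ by $(a_1 - a_2)(a_3 - a_4) \cdots (a_{n-2} - a_{n-1})$, and then specialize to $a_1 = a_2$, $a_3 = a_4$, and so on, keeping different pairs distinct. Only one term of the Pfaffian survives, namely
\[
b(x_1,x_2)\, b(x_3,x_4) \cdots b(x_{n-2}, x_{n-1}).
\]
Hence $\operatorname{Pf} A^{(n)}$ is nonzero for general $a_i$ and general points $x_i$ of $E$. By symmetry, the same holds for all the $\operatorname{Pf} A^{(i)}$.

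The resulting curve $f$ is nonconstant and lies in $Q \cap \Lambda$. It cannot lie in the genus $1$ curve $E$, so $q'(f_c) \ne 0$. Finally, $f$ maps $D'$ into $X \cap \Lambda = E$.
\end{proof}

\begin{prop} \label{residual}
Let $F/k$ be a field extension, let $(D,g) \in W_n^\circ(F)$, and put $(D',g') := \rho(D,g)$. Then
\[
g_*[D] + g'_*[D'] = \tfrac{n-1}{2}\, h \quad \text{in $\CH_0(X_F)$.}
\]
\end{prop}

\begin{proof}
The variety $X$ is a Cartier divisor on $Q$, and $f^*X = D + D'$. By the projection formula \cite[Prop.~2.3]{Fu}, the left side is the intersection of $X$ with the class $f_*[\PP^1] \in \CH_1(Q_F)$. That class has degree $n-1$.

The quadric $Q_F$ has the rational point $f(0)$. Therefore $\CH_1(Q_F) \cong \CH_0(Q')$, compatibly with degrees, where $Q'$ is the smooth quadric of dimension $N - 3 \ge 1$ obtained by splitting off a hyperbolic plane. The degree map on $\CH_0(Q')$ is injective. (For both facts see \cite[\S\S70, 71]{EKM}.) So $f_*[\PP^1]$ is $(n-1)/2$ times the class of a plane section of $Q$.
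\end{proof}

\begin{defn} \label{Phi}
Let $\Phi_1 \in \cls{W_1}$ be the class of the projection $\PP^1 \times X \to X$. For odd $n \ge 3$, define inductively
\[
\Phi_n := \rho^* \Phi_{n-2} \in \cls{W_n^\circ} = \cls{W_n}.
\]
\end{defn}

By \ref{KS}, this makes sense whether or not $\rho$ is dominant, and $\Phi_n$ has a value at every $k$-point of $W_n$.

\section{The case where the points lie on a curve section}

Fix a curve section $E = X \cap \Lambda$ and let $H \in \Pic(E)$ be its hyperplane class. For a divisor $z$ of odd degree on $E$, exactly one expression $\pm z + mH$ has degree $1$. By Riemann-Roch, it is linearly equivalent to a unique point $\sigma(z)$ of $E$.

For odd $n$, the assignment $(D,g) \mapsto \sigma(g_*[D])$ is a morphism
\[
\sigma_n \colon W_n(E) \to E.
\]
Indeed, the direct image of $\cO_D$ on $E \times W_n(E)$ is flat over $W_n(E)$. Its determinant is a family of line bundles on $E$ with fibers $\cO(g_*[D])$, and $E$ is the degree $1$ component of its own Picard scheme.

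\begin{lem} \label{sigma}
For odd $n \ge 3$, we have $\sigma_{n-2} \circ \rho = \sigma_n$ on $W_n(E) \cap W_n^\circ$.
\end{lem}

\begin{proof}
It suffices to check this at a general geometric point $(D,g)$. As in \eqref{nu}, it is enough to show that $g_*[D] + g'_*[D']$ is linearly equivalent to a multiple of $H$.

The curve $f$ lies on the quadric surface $S := Q \cap \Lambda$, on which $E$ is a Cartier divisor. The divisor in question is the intersection of $E$ with $f_*[\PP^1]$. So we need only show that $f_*[\PP^1]$ is a multiple of the hyperplane class in $\CH_1(S)$. The surface $S$ is integral, because it contains $E$ and $E$ spans $\Lambda$.

If $S$ is a cone, then $\CH_1(S)$ is generated by a line, and the hyperplane class is twice that generator. The claim holds because the degree $n-1$ is even.

If $S \cong \PP^1 \times \PP^1$, write $f = (f_1, f_2)$ where $f_j$ has degree $d_j$, so $d_1 + d_2 = n-1$. Both projections $p_j \colon E \to \PP^1$ are surjective. Hence, for each $j$, the pairs $(a_i, p_j(g(a_i)))$ are $n$ general points of $\PP^1 \times \PP^1$. They lie on the graph of $f_j$, which belongs to a complete linear system of dimension $2d_j + 1$. Therefore $2d_j + 1 \ge n$ for both $j$, and $d_1 = d_2$.
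\end{proof}

\begin{prop} \label{onE}
For every odd $n$, the pullback of $\Phi_n$ to $W_n(E)$ is the class of the morphism $\sigma_n \colon W_n(E) \to E \subset X$.
\end{prop}

\begin{proof}
This is clear for $n = 1$. For $n \ge 3$, we may compute on the open subset $W_n(E) \cap W_n^\circ$, which is dense by Lemma \ref{nonempty}. On it, $\rho$ factors through $W_{n-2}(E)$. By functoriality and induction, the pullback of $\Phi_n$ is $[\sigma_{n-2} \circ \rho]$. Now apply Lemma \ref{sigma}.
\end{proof}

\section{The class attached to a zero-cycle}

Call a finite $k$-scheme \emph{curvilinear} if it is a disjoint union of schemes $\Spec L[\eps]/(\eps^r)$, with each $L$ a finite field extension of $k$. Because $k$ is perfect, every finite subscheme of a smooth curve is curvilinear. Because $k$ is also infinite, every curvilinear scheme embeds in $\A^1$.

Let $D$ be curvilinear of odd degree $n$, and let $g \colon D \to X$ be a morphism. Choosing an embedding of $D$ in $\A^1$ gives a $k$-point of $W_n$. We write $\Phi(D,g) \in X(k)/R$ for the value of $\Phi_n$ there.

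\begin{lem} \label{family}
The class $\Phi(D,g)$ does not depend on the embedding. Moreover, let $B \subseteq \A^1$ be open, let $\cD \to B$ be finite and flat of odd degree, and let $g \colon \cD \to X$ be a morphism. If the fibers over $a, a' \in B(k)$ are curvilinear, then $\Phi(\cD_a, g) = \Phi(\cD_{a'}, g)$.
\end{lem}

\begin{proof}
We prove the second claim for $a \ne a'$ and arbitrary embeddings of the two fibers. Applied to a constant family, this gives the first claim.

The scheme $\cD$ is affine, so it has a regular function $\theta$ that restricts to the given embeddings on both fibers. Let $n$ be the degree of $\cD$ over $B$. The functions $1, \theta, \dots, \theta^{n-1}$ are a basis of the structure sheaf of $\cD$ over an open subset $B'$ of $B$ containing $a$ and $a'$. Over $B'$, the function $\theta$ embeds $\cD$ in $\A^1_{B'}$ as a relative divisor. This gives a morphism $B' \to W_n$, and Lemma \ref{line} applies.
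\end{proof}

\begin{lem} \label{cycle}
The class $\Phi(D,g)$ depends only on the cycle $g_*[D]$.
\end{lem}

\begin{proof}
We deform one connected component $T = \Spec L[\eps]/(\eps^r)$ of $D$ at a time, keeping the others constant, and use Lemma \ref{family}.

First compose $g|_T$ with the endomorphism of $T$ given by $\eps \mapsto u\eps$, for $u \in \A^1$. At $u = 1$ we have $g|_T$. At $u = 0$ we have a map that factors through $\Spec L$. So we may assume that $g|_T$ factors through a closed point $p$ of $X$.

Let $L_0$ be the residue field of $p$. Then $T = \Spec L_0[t]/(P_1)$ for a monic polynomial $P_1$, say of degree $e$, and $g_*[T] = ep$. Choose a monic polynomial $P_0$ of degree $e$ with distinct roots in $k$. The scheme
\[
\Spec L_0[u,t]/\big(uP_1 + (1-u)P_0\big)
\]
is finite and flat over the $u$-line, and it maps to $p$. Its fiber at $1$ is $T$, and its fiber at $0$ consists of $e$ disjoint copies of $p$.

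We have now replaced $(D,g)$ with a disjoint union of closed points of $X$, each repeated as often as it occurs in $g_*[D]$.
\end{proof}

Every effective zero-cycle is the cycle of such a disjoint union. So we obtain a class
\[
\Phi(z) \in X(k)/R
\]
for every effective zero-cycle $z$ of odd degree on $X$. By Proposition \ref{onE},
\begin{equation} \label{PhiE}
\text{$\Phi(z) = [\sigma(z)]$ if $z$ is supported on a curve section.}
\end{equation}

\begin{prop} \label{moving}
Let $B \subseteq \A^1$ be open, let $\cZ \to B$ be finite and flat, and let $g \colon \cZ \to X$ be a morphism. For $a \in B(k)$ put $z_a := g_*[\cZ_a]$. Let $w$ be an effective zero-cycle such that $z_a + w$ has odd degree. Then $\Phi(z_a + w)$ is the same for all $a \in B(k)$.
\end{prop}

\begin{proof}
Replace $\cZ$ with the disjoint union of the normalizations of its reduced irreducible components, each repeated according to its multiplicity in $\cZ$. This does not change the cycles $z_a$ \cite[Lemma 1.7.2 and Prop.~1.4]{Fu}. Since $k$ is perfect, $\cZ$ is now a smooth curve, finite and flat over $B$. So all its fibers over $B(k)$ are curvilinear. Add a constant family with cycle $w$, and apply Lemmas \ref{family} and \ref{cycle}.
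\end{proof}

\section{Complete intersections}

Rational equivalence relates $x + w$ to $y + w$ for an auxiliary cycle $w$ over which we have no control. In this section we remove $w$.

A \emph{complete intersection cycle} is the cycle of a finite scheme of the form $X \cap \{F_1 = \cdots = F_{N-2} = 0\}$, where the $F_i$ are forms of a common degree $d$. Its class is $d^{N-2}h$. Since the $F_i$ form a regular sequence in the local rings of $X$ at the points of this scheme, replacing each $F_i$ with $F_i^e$ multiplies the cycle by $e^{N-2}$.

\begin{lem} \label{complete}
For every effective zero-cycle $w$ there is an effective zero-cycle $w'$ such that $w + w'$ is a complete intersection cycle.
\end{lem}

\begin{proof}
For large $d$, the forms of degree $d$ vanishing on the support of $w$ have no other common zero. Since $k$ is infinite, $N-2$ general such forms cut out a finite subscheme of $X$. Replace them with a sufficiently high power.
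\end{proof}

\begin{prop} \label{cancel}
If $x \in X(k)$ and $z$ is a complete intersection cycle, then $\Phi(x + z) = [x]$.
\end{prop}

\begin{proof}
By Lemma \ref{bertini}, $x$ lies on a curve section $E$, cut out on $X$ by linear forms $\ell_1, \dots, \ell_{N-3}$. Let $\ell_{N-2}$ be a linear form that does not vanish identically on $E$, and let $h_0$ be its divisor on $E$.

Let $z$ be defined by forms $F_i$ of degree $d$. Consider the subscheme $\cZ$ of $X \times \A^1$ defined by the $N-2$ equations
\[
(1-u)F_i + u\,\ell_i^d = 0.
\]
Its fibers at $0$ and $1$ are finite. So $\cZ$ is finite over an open set $B \subseteq \A^1$ containing $0$ and $1$. It is flat over $B$, because the equations form a regular sequence on each fiber of $X \times B \to B$. The cycles of the fibers at $0$ and $1$ are $z$ and $d^{N-2}h_0$.

By Proposition \ref{moving} and \eqref{PhiE},
\[
\Phi(x+z) = \Phi(x + d^{N-2}h_0) = [\sigma(x + d^{N-2}h_0)].
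\]
The divisor $h_0$ has class $H$, so the last term is $[x]$.
\end{proof}

\begin{borel}{Proof that (2) implies (1)} \label{imp21}
Let $x$ and $y$ be distinct $k$-points with the same class in $\CH_0(X)$. By the definition of rational equivalence, there are a smooth projective curve $C$, possibly disconnected, a morphism $g \colon C \to X$, and a finite morphism $\pi \colon C \to \PP^1$ such that
\[
g_*\pi^*(0) - g_*\pi^*(\infty) = x - y.
\]
Hence $g_*\pi^*(0) = x + w$ and $g_*\pi^*(\infty) = y + w$ for some effective zero-cycle $w$.

Choose $w'$ as in Lemma \ref{complete}. The cycle $x + w + w'$ has odd degree, since the degree of $w + w'$ is divisible by $4$. Apply Proposition \ref{moving} to $\pi$ over the affine line $\PP^1 \setminus \{1\}$, and use Proposition \ref{cancel} at both ends. We obtain
\[
[x] = \Phi(x + w + w') = \Phi(y + w + w') = [y].
\]
So $x$ and $y$ are $R$-equivalent. \hfill$\qed$
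\end{borel}

\section{Zero-cycles of degree one}

We pass from good points to arbitrary points by specialization, as is done for del Pezzo surfaces in \cite{CT20}.

\begin{prop} \label{point}
Let $F/k$ be a field extension, let $n$ be odd, and let $(D,g) \in W_n(F)$. Then $\nu(g_*[D])$ is the class of an $F$-point of $X$.
\end{prop}

\begin{proof}
We use induction on $n$, for all $F$ at once. The case $n = 1$ is trivial, so let $n \ge 3$.

Suppose first that $(D,g)$ is good, and put $(D',g') := \rho(D,g)$. By Proposition \ref{residual} and \eqref{nu}, we have $\nu(g_*[D]) = \nu(g'_*[D'])$. The induction hypothesis applies to the right side.

In general, $W_n$ is smooth and $W_n^\circ$ is geometrically dense in it. So $(D,g)$ lifts to an $F[[u]]$-point $(\tilde D, \tilde g)$ whose generic fiber is good. By the previous paragraph, the claim holds for that generic fiber. Now apply the specialization homomorphism
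\[
\CH_0(X_{F((u))}) \to \CH_0(X_F)
\]
of \cite[\S20.3]{Fu}. It sends $h$ to $h$. It sends the cycle of the generic fiber to $g_*[D]$, because $\tilde D$ is flat. It sends a rational point to a rational point, because $X$ is proper.
\end{proof}

\begin{borel}{Proof of the last claim of Theorem \ref{MT}} \label{furthermore}
Write a zero-cycle of degree $1$ as $z - w$ with $z$ and $w$ effective. Choose $w'$ as in Lemma \ref{complete}. Then the class of $z - w$ is $(z + w') - mh$ for some $m$, so it equals $\nu(z + w')$. The effective cycle $z + w'$ has odd degree $n$, and it is the cycle of a $k$-point of $W_n$. Proposition \ref{point} completes the proof. \hfill$\qed$
\end{borel}

\section{The quadric fibration at a point} \label{form}

In this section $q, q'$ may be any basis of the pencil. We write $A_0$ for the subgroup of $\CH_0$ consisting of classes of degree $0$.

\begin{borel}{The fibration} \label{fibration}
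The following construction is classical, see \cite[\S3]{CSS}. Fix $x \in X(k)$. For $s \in \PP^1$, write $\varphi_s$ and $\beta_s$ for the corresponding member of the pencil and its polar form. Put
\[
Y := \{ (s, [u]) \in \PP^1 \times \PP(V/kx) \mid \beta_s(x,u) = \varphi_s(u) = 0 \}.
\]
Since $X$ is smooth at $x$, the linear form $\beta_s(x, \cdot)$ is nonzero for every $s$. So, locally on $\PP^1$, the form $\varphi_s$ is the orthogonal sum of a hyperbolic plane and the form $\psi_s$ that it induces on $x^\perp/x$.

Consequently $\pi \colon Y \to \PP^1$ is a fibration in quadrics of dimension $N-3$, and its discriminant has only simple zeros. Hence $Y$ is smooth, and $\pi$ is admissible in the sense of \cite{CSk93}. We write $\psi$ for the form over $k(s)$ that defines the generic fiber.

If $y \in X$ and $\beta(x,y) \ne 0$, then $\beta_s(x,y)$ vanishes for exactly one $s = s(y)$ in $\PP^1$. The map $y \mapsto (s(y), [y])$ is birational from $X$ to $Y$. Its inverse sends a line through $x$ in the quadric $\varphi_s = 0$ to the second point where that line meets $X$. By birational invariance \cite[Ex.~16.1.11]{Fu}, we get an isomorphism
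\begin{equation} \label{bir}
A_0(X) \cong A_0(Y) = \ker\big(\pi_* \colon \CH_0(Y) \to \CH_0(\PP^1)\big),
\end{equation}
compatible with extension of $k$.
\end{borel}

Let $\mathcal{N}_\psi$ be the subgroup of $k(s)^\times$ generated by the products of two nonzero values of $\psi$. By Knebusch's norm principle, it is also the subgroup generated by norms from the finite extensions of $k(s)$ that make $\psi$ isotropic. We use the following result of Colliot-Th\'el\`ene and Skorobogatov \cite[Th.~4.2]{CSk93}: \emph{the rule that sends a cycle $z$ with $\pi_* z = \dv(f)$ to $f$ defines an injective homomorphism}
\begin{equation} \label{delta}
A_0(Y) \to k(s)^\times / k^\times \mathcal{N}_\psi.
\end{equation}

\begin{borel}{Proof that (2) is equivalent to (3)} \label{imp23}
If $\beta(x,y) = 0$, then $x = y$ or the line through $x$ and $y$ lies in $X$. In either case both conditions hold. So assume that $\beta(x,y) \ne 0$.

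The tangent space to $X$ at $x$ is not contained in $X$. Hence there is a vector $v \in V$ with $\beta(x,v) = 0$ and $\varphi(v) \ne 0$. It defines a $k$-point of the exceptional divisor in the blow-up of $X$ at $x$.

For a point $x + \eps u$ of $X$ with $\eps \ne 0$, we have $\beta(x,u) = -\eps \varphi(u)$. So the map from the blow-up to $Y$ is defined at the point given by $v$, and it sends that point into the fiber over the zero of $\varphi_s(v)$. It follows that \eqref{bir} and \eqref{delta} send the class of $y - x$ to
\[
\beta(x,y)/\varphi(v).
\]
Thus (2) holds if and only if $\beta(x,y)$ lies in $k^\times \varphi(v)\, \mathcal{N}_\psi$. Since $\varphi(v)$ is a value of $\psi$, the coset $\varphi(v)\,\mathcal{N}_\psi$ consists of the products of an odd number of nonzero values of $\psi$. This is condition (3). \hfill$\qed$
\end{borel}

\section{Final observations}

\begin{borel}{Proof of Corollary \ref{number}} \label{pf.number}
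We may assume that $X$ has a $k$-point, and we form $Y$ as in \ref{fibration}. By Theorem \ref{MT} and \eqref{bir}, the set $X(k)/R$ is in bijection with $A_0(Y)$.

Consider an admissible quadric fibration $Y$ over $\PP^1$, defined over a number field. The group $A_0(Y)$ is known to be finite: see \cite{Bl} and \cite{CT83} for $\dim Y = 2$, \cite{CSk93} for $\dim Y = 3$, and \cite{PS} for $\dim Y \ge 4$. This proves the first claim.

If $N \ge 6$, then $\dim Y \ge 4$. In that case Parimala and Suresh \cite{PS} prove that the map
\[
A_0(Y) \to \bigoplus_{v \text{ real}} A_0(Y_{k_v})
\]
is injective. For $v$ real, the $R$-equivalence classes on $X(k_v)$ are its connected components \cite{Ko}. So two $k$-points that lie in the same component at every real place are rationally equivalent over each real $k_v$, hence over $k$. By Theorem \ref{MT}, they are $R$-equivalent over $k$. The converse is clear. \hfill$\qed$
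\end{borel}

\begin{eg}
Let $N \ge 6$, and let $a_2, \dots, a_N$ be distinct positive rational numbers with $a_2 = 9/16$. The equations
\[
x_0^2 = x_1^2 + \cdots + x_N^2, \qquad x_1^2 = a_2 x_2^2 + \cdots + a_N x_N^2
\]
define a smooth variety $X$ over $\Q$. Its real locus consists of two spheres, distinguished by the sign of $x_0x_1$. Both contain rational points, namely $(5 : \pm 3 : 4 : 0 : \cdots : 0)$. So $X(\Q)$ has exactly two $R$-equivalence classes, and the class of a point is given by the sign of $x_0x_1$.
\end{eg}

The theorem also yields a version of Springer's theorem for rational curves.

\begin{cor}
If two $k$-points of $X$ become $R$-equivalent over an extension of odd degree, then they are $R$-equivalent over $k$.
\end{cor}

\begin{proof}
By restriction and corestriction, their difference in $A_0(X)$ is killed by an odd integer. It is also killed by $2$, by \eqref{bir} and \eqref{delta}, because $\mathcal{N}_\psi$ contains the squares. So it is zero, and Theorem \ref{MT} applies.
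\end{proof}

Applying Theorem \ref{MT} over every extension of $k$ shows that two standard weakenings of rationality coincide for $X$.

\begin{cor} \label{universal}
Suppose that $k$ has characteristic $0$. The set $X(F)/R$ has exactly one element for every field $F \supseteq k$ if and only if the degree map $\CH_0(X_F) \to \Z$ is an isomorphism for every field $F \supseteq k$. \hfill$\qed$
\end{cor}

\begin{borel}{Vista}
Both conditions in Corollary \ref{universal} hold when $X$ is retract rational. One can ask: \emph{Do they imply that $X$ is retract rational?} The argument above does not decide this, because it controls the values of $\Phi_n$ at degenerate points only up to $R$-equivalence.
\end{borel}

\end{document}
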